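\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\d{\partial}
\newcommand{\ee}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\renewcommand{\div}{{\rm div}\,}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\title{Non-uniqueness of Leray solutions\\ for the 3D quasi-geostrophic system}
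\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The dissipative 3D quasi-geostrophic system has no vortex stretching and is globally well-posed for smooth data. We prove that its Leray solutions are nevertheless not unique, without any external force, and for all values of the Froude number, the viscosity and the thermal diffusivity. Uniqueness fails for a dense set of data in $H^s$ for every $s<\frac12$, and this range is optimal. We then show that the quasi-geostrophic limit itself can fail: for a dense set of finite energy data, the global smooth solutions of the Primitive Equations issued from a regularization of the datum have no limit as the Rossby number goes to zero. The main step is the instability of an exact self-similar vortex, which we obtain by counting the negative directions of an indefinite Hermitian form. No computer assistance is used.
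\end{abstract}

\section{Introduction}

\subsection{Presentation of the model}

In the terminology of \cite{Chemin, FCLp}, the Primitive Equations are the Boussinesq equations for a viscous fluid in $\R^3$ under fast rotation and strong stratification:
\begin{equation}
\begin{cases}
\d_t U_\ee +v_\ee\cdot \n U_\ee -L U_\ee +\frac{1}{\ee} \cA U_\ee=\frac{1}{\ee} (-\n \Phi_\ee, 0),\\
\div v_\ee=0,\\
{U_\ee}_{|t=0}=U_{0,\ee}.
\end{cases}
\label{PE}
\tag{$PE_\ee$}
\end{equation}
Here $U_\ee=(v_\ee,\theta_\ee)$ collects the velocity and the potential temperature, $\ee$ is the Rossby number, and for $U=(v,\theta)$,
$$
LU=(\nu\D v,\nu'\D\theta),\qquad \cA U=(-v^2,\,v^1,\,F^{-1}\theta,\,-F^{-1}v^3).
$$
Throughout, the viscosity $\nu$, the thermal diffusivity $\nu'$ and the Froude number $F$ are arbitrary positive constants. Set
$$
\D_F=\d_1^2+\d_2^2+F^2\d_3^2,\qquad \cU=(-\d_2,\,\d_1,\,0,\,-F\d_3).
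$$
The fields of the form $\cU\psi$ are called quasi-geostrophic, and we write $H^s_{QG}$ for the space of those which lie in $H^s$. The potential vorticity of $U$ is $\Om(U)=\d_1v^2-\d_2v^1-F\d_3\theta$, and $\cQ U=\cU\D_F^{-1}\Om(U)$ is the orthogonal projection on quasi-geostrophic fields. The limit of \eqref{PE} as $\ee\to0$ is the 3D quasi-geostrophic system
\begin{equation}
\begin{cases}
\d_t \Om +v\cdot\n \Om -\G \Om =0,\\
U=(v,\theta)=\cU\D_F^{-1}\Om,\\
U_{|t=0}=U_0,
\end{cases}
\label{QG}
\tag{$QG$}
\end{equation}
where $\G=\D\D_F^{-1}(\nu\d_1^2+\nu\d_2^2+\nu'F^2\d_3^2)$. For a quasi-geostrophic field one has $\Om(v\cdot\n U)=v\cdot\n\Om(U)$ and $\cQ LU=\G U$ (see \cite{Chemin,FC2}), so that \eqref{QG} also reads
\begin{equation}
\d_tU+\cQ\,\div(v\otimes U)-\G U=0,\qquad U=\cQ U.
\label{QGvel}
\end{equation}

\begin{rem}
\sl{When $\nu=\nu'$ or $F=1$, $\G$ is a differential operator. Otherwise it is non-local, and Charve \cite{FCLp} points out that the kernel of $e^{t\G}$ takes negative values. No maximum principle will be available to us.}
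\end{rem}

\begin{defi}
\sl{A Leray solution of \eqref{QG} with datum $U_0\in L^2_{QG}$ is a weakly continuous map $U:\R_+\to L^2_{QG}$ with $U(0)=U_0$ and $\n U\in L^2(\R_+,L^2)$, which solves \eqref{QGvel} in the sense of distributions and satisfies, for all $t\geq0$,
\begin{equation}
\|U(t)\|_{L^2}^2+2\int_0^t\big(\nu\|\n v\|_{L^2}^2+\nu'\|\n\theta\|_{L^2}^2\big)dt'\leq\|U_0\|_{L^2}^2.
\label{energy}
\end{equation}}
\end{defi}

Charve \cite{FC} proved that such solutions exist for every $U_0\in L^2_{QG}$. For $F\neq1$ he showed, by a compactness argument, that they arise as limits of Leray solutions of \eqref{PE}. He also proved that \eqref{QG} is globally well-posed for large data in $H^1$ \cite{FC2}, and then in $H^{\frac12+\delta}$ \cite{FC4}. For data with this kind of regularity, the convergence of the solutions of \eqref{PE} has been studied in great detail: see \cite{FC2,FC4,FCenh,FCsharp} for $F\neq1$, \cite{Chemin,FCF1} for $F=1$, and \cite{FCLp,FCpatch} for regularized vortex patches.

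These results rest on the fact that \eqref{QG} has no stretching term, so that $\|\Om\|_{L^2}$ cannot increase. For this reason \eqref{QG} is regarded in \cite{FCLp} as closer to the 2D Navier-Stokes system than to the 3D one. In two dimensions Leray solutions are unique, and the theory is complete in the energy space. It is then natural to ask:
\begin{enumerate}
\item Are the Leray solutions of \eqref{QG} unique?
\item Does the quasi-geostrophic limit exist for every finite energy datum, without extraction of a subsequence?
\end{enumerate}
We answer the first question in the negative, and also the second one in the setting of regularized data.

Let us recall what is known for related equations. For the 3D Navier-Stokes system, Jia and \v Sver\'ak \cite{JS} reduced non-uniqueness to spectral assumptions on a self-similar solution. Building on Vishik's unstable vortex \cite{Vishik}, Albritton, Bru\'e and Colombo \cite{ABC} carried out this program with an external force, which leaves one free to choose the profile. See \cite{MS} for the forced 2D Navier-Stokes and surface quasi-geostrophic equations. Without a force, unstable profiles were obtained with computer assistance by Hou, Wang and Yang \cite{HWY} and by Cadiot, Ionescu, Jia and Palasek \cite{CIJP}. A different construction, by a cascade, is given by Hou, Qin, Song and Zhang \cite{HQSZ}. None of these results covers \eqref{QG}. For the 3D quasi-geostrophic system, the only non-uniqueness theorem known to us is that of Novack \cite{Novack}, obtained by convex integration for rough solutions of the inviscid equations.

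\subsection{Statement of the main results}

\begin{thm}\sl{(Non-uniqueness) Let $F,\nu,\nu'>0$. There exists a function $\psi_0\in C^\infty(\R^3\setminus\{0\})$, homogeneous of degree $0$, and for each integer $d\geq1$ a number $A_d>0$, with the following property. Let $A\geq A_d$, and let $\chi,\phi\in C_c^\infty(\R^3)$ with $\chi=1$ near the origin. Then \eqref{QG}, with the compactly supported datum
\begin{equation}
U_0=\cU\big(A\chi\psi_0+\phi\big),
\label{datum}
\end{equation}
has a family of Leray solutions indexed by a ball of $\R^d$, no two of which agree on any interval $[0,T]$, $T>0$. Each of them is smooth for $t>0$, satisfies \eqref{energy} with equality, and obeys
\begin{equation}
U-e^{t\G}U_0\in C(\R_+,H^1),\qquad \sup_{0<t\leq1}\sqrt t\,\|U(t)\|_{L^\infty}<\infty.
\label{bounds}
\end{equation}
If $\nu=\nu'$ or $F=1$, one can take $\psi_0(x)=-x_3\,(x_1^2+x_2^2+F^{-2}x_3^2)^{-\frac12}$.}
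\label{th1}
\end{thm}

\begin{rem}
\sl{The datum is smooth outside the origin, where it behaves like $|x|^{-1}$. It belongs to the critical space $L^{3,\infty}$ and to $H^s$ for all $s<\frac12$. By \eqref{bounds}, the solutions are continuous in time with values in these Sobolev spaces, and they stay bounded in $L^{3,\infty}$.}
\end{rem}

In \cite{FCpatch}, rough data are smoothed at a scale depending on $\ee$ before being used in \eqref{PE}. Our second theorem shows that, in the energy space, such a procedure need not select a limit.

\begin{thm}\sl{(Failure of the quasi-geostrophic limit) Let $U_0^0$ be any of the data \eqref{datum} and let $\delta>0$. There exists $U_0\in L^2_{QG}$ with $\|U_0-U_0^0\|_{H^1}\leq\delta$ such that:
\begin{enumerate}
\item for all small enough $\ee$, System \eqref{PE} with the well-prepared datum
$$
U_{0,\ee}=e^{\G/|\ln\ee|}U_0
$$
has a unique global smooth solution $U_\ee\in C(\R_+,H^1)$;
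\item there are $T>0$ and $H\in C_c^\infty(\R^3,\R^4)$ such that
$$
\liminf_{\ee\to0}\,(U_\ee(T)|H)_{L^2}<\limsup_{\ee\to0}\,(U_\ee(T)|H)_{L^2},
$$
and $U_\ee$ has no limit in the sense of distributions on $]0,\infty[\times\R^3$.
\end{enumerate}}
\label{th2}
\end{thm}

Both theorems are sharp on the Sobolev scale. The second half of the next statement is classical, and we include it for comparison.

\begin{cor}
\sl{If $0\leq s<\frac12$, the data of Theorem \ref{th1} and the data of Theorem \ref{th2} are both dense in $H^s_{QG}$. If $U_0\in H^{\frac12}_{QG}$, then \eqref{QG} has exactly one Leray solution, and the solutions of \eqref{PE} with data $e^{\G/|\ln\ee|}U_0$ converge to it in $L^\infty(\R_+,L^2)$.}
\label{cor1}
\end{cor}

\begin{rem}
\sl{We do not decide whether the Leray solutions of \eqref{PE} with a fixed, unregularized datum converge. This would require control of \eqref{PE} at scales below $\sqrt\ee$, where it behaves like the 3D Navier-Stokes system.}
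\end{rem}

Let us describe the ideas. The nonlinearity of \eqref{QG} vanishes on axisymmetric stream functions. Hence \eqref{QG} has an infinite dimensional \emph{vector space} of self-similar solutions, all given by the linear flow $e^{t\G}$ (see \cite{BC} on homothetic self-similar solutions in the Navier-Stokes setting). At large amplitude, their stability is governed by the inviscid equation. We choose a vortex which turns one way above the plane $x_3=0$ and the other way below. Far from its core, the eigenvalue problem for the first azimuthal mode involves the potential $-6|x|^{-2}$. The Hardy constant for this mode is $\frac94$ on functions even in $x_3$, and $\frac{25}4$ on odd functions. Since
$$
\tfrac94<6<\tfrac{25}4,
$$
there are infinitely many negative directions of the first kind and only finitely many of the second. We show that this imbalance forces infinitely many unstable eigenvalues. As $\G$ has no maximum principle, the core may contain critical layers, and we prove that they affect only finitely many directions.

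Several ingredients are borrowed. The passage from instability to non-uniqueness follows \cite{JS}, with the unstable coordinates used as free parameters as in \cite{JS,HWY}. The large amplitude argument of Section \ref{secvisc} is that of \cite{ABC}, after \cite{Vishik}. Finding an eigenvalue by continuation in the spectral parameter is an idea of Lin \cite{Lin}, and our count is in the spirit of the index theorems of \cite{LZ}. Instabilities of baroclinic vortices are familiar in layer models \cite{Flierl}. For linear transport equations, it is known that smoothing may fail to select a solution \cite{DG}.

Here is the plan. The vortex is constructed in Section 2 and proved to be unstable in Section 3. Sections 4 and 5 contain the proofs of the theorems and of the corollary. The appendix collects estimates for smooth solutions of \eqref{QG} and \eqref{PE}.

\begin{rem}
\sl{The letters $C$ and $c$ stand for positive constants which may vary from one formula to the next. They may depend on $F,\nu,\nu'$, and on $\psi_0$ and $A$ once these have been fixed. We write $\langle x\rangle=(1+|x|^2)^{\frac12}$.}
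\end{rem}

\section{A self-similar vortex}

\subsection{The semigroup on homogeneous data}

In Sections 2 to 5 we use the vertical variable $z=x_3/F$, and we keep the notation $x=(x_h,z)$, with $r=|x_h|$. This changes all norms by constants only. Now $\D_F$ becomes $\D$, $\cU=(-\d_1^{\perp},\ldots)$ becomes $(-\d_2,\d_1,0,-\d_z)$, and $\G=-q(D)$ with
$$
q(\xi)=\frac{(|\xi_h|^2+F^{-2}\xi_3^2)\,(\nu|\xi_h|^2+\nu'\xi_3^2)}{|\xi|^2}.
$$
This symbol is smooth and positive outside the origin, homogeneous of degree $2$, axisymmetric and even.

We will use a standard consequence of the dyadic decomposition (see \cite{Stein}, Chapter VI, Section 4). If $m$ is smooth on $\R^3\setminus\{0\}$ and $k\geq0$, then
\begin{equation}
|\d^\gamma m(\xi)|\leq C_\gamma|\xi|^{k-|\gamma|}\ \mbox{ for all }\gamma\quad\Longrightarrow\quad|\mathcal F^{-1}m(x)|\leq C|x|^{-3-k}\ \mbox{ for }x\neq0.
\label{symb}
\end{equation}
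The symbol $e^{-q}-1$ satisfies this assumption with $k=2$. So the kernel of $e^\G$ and all its derivatives are integrable, as shown in \cite{FCLp}.

Let $\cH$ be the space of real functions in $C^\infty(\R^3\setminus\{0\})$ which are homogeneous of degree $0$, axisymmetric, and odd in $z$. For a smooth axisymmetric function $g$ which is odd in $z$, we put
$$
\cD g=\frac{\d_rg}{rz},\qquad\mbox{so that}\qquad\n_hg=z\,(\cD g)\,x_h.
$$
If $g$ is smooth on $\R^3$, then $\d_1g$ is odd in both $x_1$ and $z$, and therefore
\begin{equation}
\cD g(x)=\int_0^1\!\!\int_0^1(\d_1^2\d_zg)(sx_1,x_2,s'z)\,ds\,ds'.
\label{Dformula}
\end{equation}
Thus $\cD g$ is smooth and even in $z$. Applying \eqref{Dformula} after a radial cut-off, we also see that the supremum of $|\cD g|$ on the unit sphere is controlled by the $C^3$ norm of $g$ on the shell $\{\frac12\leq|x|\leq2\}$.

\begin{lem}
\sl{Let $\psi\in\cH$ and $\Psi=e^\G\psi$. Then $\Psi$ is smooth, axisymmetric and odd in $z$, and $|\d^\gamma\Psi|\leq C_\gamma\langle x\rangle^{-|\gamma|}$. Moreover, as $|x|\to\infty$,
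$$
\cD\Psi=\cD\psi+O(|x|^{-5}),\qquad\cD\D\Psi=\cD\D\psi+O(|x|^{-7}).
$$
The leading terms are homogeneous of degrees $-3$ and $-5$.}
\label{lemfar}
\end{lem}
\textbf{Proof:} The derivatives of $\Psi$ are bounded because $\psi$ is bounded. The Fourier transform of $\n\psi$ is homogeneous of degree $-2$ and smooth outside the origin. Hence $(e^{-q}-1)\widehat{\n\psi}$ satisfies the assumption of \eqref{symb} with $k=0$, and
$$
|\d^\gamma(\Psi-\psi)(x)|\leq C_\gamma|x|^{-2-|\gamma|}\qquad\mbox{for }|\gamma|\geq1.
$$
Since $\Psi-\psi$ vanishes on $z=0$, the function $\Psi(R\,\cdot)-\psi$ is $O(R^{-2})$ in $C^5$ of the shell. We apply $\cD$ and $\cD\D$ to it and rescale. $\blacksquare$

\subsection{Choice of the profile}

\begin{prop}
\sl{There exist $\psi_0\in\cH$ and $R>0$ such that, with $\Psi=e^\G\psi_0$, the functions $a=\cD\Psi$ and $b=\cD\D\Psi$ satisfy:
\begin{enumerate}
\item $\n a\neq0$ at each point where $a=0$;
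\item for $|x|\geq R$, one has $a>0$ and $-6.2\leq|x|^2\,b/a\leq-5$.
\end{enumerate}
If $\nu=\nu'$ or $F=1$, one can take $\psi_0=-z/|x|$.}
\label{propprofile}
\end{prop}
\textbf{Proof:} Let $\psi_*=-z/|x|$ and $\Psi_*=e^\G\psi_*$. We have $\D\psi_*=2z|x|^{-3}$, so
\begin{equation}
\cD\psi_*=|x|^{-3},\qquad\cD\D\psi_*=-6|x|^{-5}.
\label{six}
\end{equation}
By Lemma \ref{lemfar}, $\psi_*$ satisfies the second property.

If $\nu=\nu'$ or $F=1$, the kernel of $e^\G$ is a Gaussian. Write
$$
\psi_*=-\pi^{-\frac12}\int_0^\infty ze^{-s|x|^2}s^{-\frac12}ds.
$$
The operator $e^\G$ maps $-ze^{-s|x|^2}$ to a positive multiple of $-ze^{-s_1r^2-s_2z^2}$ with $s_1,s_2>0$, and $\cD$ of this function is positive. So $\cD\Psi_*>0$ everywhere, and the first property holds trivially.

In the general case we perturb $\psi_*$. Fix $R_0$ such that $\cD\Psi_*\geq\frac12|x|^{-3}$ for $|x|\geq R_0$. We claim that there is $\psi_1\in\cH$ such that $\Psi_1=e^\G\psi_1$ satisfies $\cD\Psi_1>0$ on $\{|x|\leq R_0\}$.

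Take $h\geq0$ homogeneous of degree $0$, smooth on the sphere, axisymmetric, even, supported in $\{|\xi_h|\leq\eta|\xi|\}$, and normalized by $\int_{S^2}\omega_1^2h(\omega)d\omega=1$. Define
$$
\widehat{\psi_1}={\rm p.v.}\ i\xi_3|\xi|^{-4}h(\xi).
$$
This is an odd Calder\'on-Zygmund kernel, smooth outside the origin, so $\psi_1\in\cH$. In polar coordinates,
$$
\d_1^2\d_z\Psi_1(x)=\frac1{(2\pi)^3}\int_{S^2}\omega_1^2\omega_3^2\,h(\omega)\int_0^\infty\cos(\rho\,\omega\cdot x)\,e^{-\rho^2q(\omega)}\rho^2\,d\rho\,d\omega.
$$
As $\eta\to0$, the probability measure $\omega_1^2h\,d\omega$ concentrates at the poles. Let $q_0=q(0,0,1)$. By \eqref{Dformula} we get, locally uniformly in $x$,
$$
(2\pi)^3\,\cD\Psi_1(x)\longrightarrow\int_0^\infty\frac{\sin(\rho z)}{z}\,e^{-q_0\rho^2}\rho\,d\rho=\frac{\sqrt\pi}{4q_0^{3/2}}\,e^{-z^2/(4q_0)}>0.
$$
The claim follows by fixing $\eta$ small.

Now let $\psi_0=\psi_*+s\psi_1$. If $|s|$ is small, Lemma \ref{lemfar} shows that $a\geq\frac14|x|^{-3}$ for $|x|\geq R_0$. Together with \eqref{six}, it also gives the second property for some $R\geq R_0$. By Sard's theorem we can choose such an $s$ so that $-s$ is a regular value of $\cD\Psi_*/\cD\Psi_1$ on $\{|x|<R_0\}$. The first property then holds. $\blacksquare$
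\\

From now on $\psi_0$, $\Psi$, $a$, $b$ and $R$ are fixed. For $w\in L^2$ we set
$$
v[w]=(-\d_2,\d_1,0)\D^{-1}w\in\dot H^1\subset L^6,
$$
and we define $\bar w=\D\Psi\in H^1$ and $\bar v=v[\bar w]=(-\d_2\Psi,\d_1\Psi,0)$. With $\cR=x_1\d_2-x_2\d_1$,
\begin{equation}
\bar v\cdot\n w=za\,\cR w,\qquad v[w]\cdot\n\bar w=-zb\,\cR\D^{-1}w.
\label{polar}
\end{equation}
In particular $\bar v\cdot\n\bar w=0$. So, for \emph{every} amplitude $A$, the function
$$
e^{t\G}(A\D\psi_0)=At^{-1}\bar w(x/\sqrt t)
$$
is an exact solution of \eqref{QG}.

\section{Instability of the vortex}

In this section, functions are complex valued. Let
$$
\cT w=-\bar v\cdot\n w,\qquad\cC w=-v[w]\cdot\n\bar w,\qquad X_1=\{w\in L^2,\ \cR w=iw\}.
$$
The operator $\cC$ is compact on $L^2$: approximate $\n\bar w$ in $L^3$ by test functions and use Rellich's theorem. Both operators commute with horizontal rotations. By \eqref{polar}, on $X_1$ the operator $\cT$ is the multiplication by the bounded function $-iza$, and $\cC w=izb\,\D^{-1}w$.

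\subsection{The inviscid problem}

\begin{prop}
\sl{For every $\sigma_1\in]0,1]$, the operator $\cT+\cC$ on $X_1$ has an eigenvalue in $]0,\sigma_1]$. In particular it has infinitely many positive eigenvalues.}
\label{propinv}
\end{prop}

Let $E=\{\phi\in\dot H^1(\R^3),\ \cR\phi=i\phi\}$, with norm $\|\n\phi\|_{L^2}$. For $\sigma>0$, set
$$
W_\sigma=\frac{zb}{za-i\sigma}.
$$
Since $|W_\sigma|\leq C\sigma^{-1}\langle x\rangle^{-4}$, this function belongs to $L^{\frac32}\cap L^3$, and it depends continuously on $\sigma$ in these spaces. It is enough to find $\sigma\in]0,\sigma_1]$ and a non-zero $\phi\in E$ such that
\begin{equation}
-\D\phi+W_\sigma\phi=0.
\label{Rayleigh}
\end{equation}
Indeed, $w=\D\phi=W_\sigma\phi$ then lies in $X_1\setminus\{0\}$, and the identity $(za-i\sigma)w=zb\,\phi$ is the same as $(\cT+\cC)w=\sigma w$.

Let $J\phi(x_h,z)=\phi(x_h,-z)$, and write $E=E_e\oplus E_o$ for the splitting into even and odd functions of $z$. As $a$ and $b$ are even, we have $JW_\sigma=\overline{W_\sigma}$. Therefore the form
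$$
B_\sigma(\phi,\phi')=\int_{\R^3}\Big(\n\phi\cdot\overline{\n J\phi'}+W_\sigma\,\phi\,\overline{J\phi'}\Big)dx
$$
is \emph{Hermitian} on $E$. It is represented by $J+M_\sigma$, where $M_\sigma$ is compact, self-adjoint and norm continuous in $\sigma$. Since $W_\sigma$ is axisymmetric, every element of the kernel of $J+M_\sigma$ solves \eqref{Rayleigh}.

The function $\Re W_\sigma$ is even in $z$ and $\Im W_\sigma$ is odd. So for $\phi=\phi_e+\phi_o$,
\begin{equation}
B_\sigma(\phi,\phi)=I_\sigma(\phi_e)-I_\sigma(\phi_o)-2\int\Im W_\sigma\;\Im(\phi_o\overline{\phi_e})\,dx,
\label{split}
\end{equation}
where
$$
I_\sigma(\phi)=\int\big(|\n\phi|^2+\Re W_\sigma\,|\phi|^2\big)dx.
$$

\begin{lem}
\sl{There is a closed subspace $E_o'\subset E_o$, of finite codimension $n_0$, such that
$$
I_\sigma(\phi)\geq\tfrac1{250}\|\n\phi\|_{L^2}^2\qquad\mbox{for all }\phi\in E_o'\mbox{ and all }\sigma\in]0,1].
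$$}
\label{lemodd}
\end{lem}
\textbf{Proof:} Let $0\leq\chi_0\leq1$ be smooth, equal to $1$ on $\{|x|\leq R\}$, and supported in the interior of a ball $B$.

An element of $E_o$ only contains spherical harmonics of order $1$ which are odd in $z$. Their degree $\ell$ is at least $2$. Adding the radial Hardy inequality to the angular term $\ell(\ell+1)\geq6$ gives
$$
\int|\n\phi|^2dx\geq\frac{25}4\int\frac{|\phi|^2}{|x|^2}dx.
$$
For $|x|\geq R$ we have $|W_\sigma|\leq|b/a|\leq6.2\,|x|^{-2}$. Hence
\begin{equation}
\int|\n\phi|^2dx+\int(1-\chi_0)\,\Re W_\sigma\,|\phi|^2dx\geq\frac1{125}\|\n\phi\|_{L^2}^2.
\label{farHardy}
\end{equation}

In the core, $W_\sigma$ need not stay bounded as $\sigma\to0$. We claim that, all the same,
\begin{equation}
\Big|\int\chi_0W_\sigma|\phi|^2dx\Big|\leq C\|\phi\|_{L^3(B)}\|\n\phi\|_{L^2},
\label{core}
\end{equation}
with $C$ independent of $\sigma\in]0,1]$. By a partition of unity, we may assume that $\chi_0$ is supported in a small neighbourhood of a given point $x^0$.

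If $a(x^0)\neq0$, then $|W_\sigma|\leq|b/a|\leq C$ near $x^0$ and there is nothing to prove. If $a(x^0)=0$, there is a smooth vector field $Z$ near $x^0$ such that $Z\cdot\n(za)=z$. To see this, we use the first property of Proposition \ref{propprofile}:
\begin{itemize}
\item if $z\neq0$ at $x^0$, then $\n(za)=z\n a\neq0$ at $x^0$, and we take $Z=z\n(za)/|\n(za)|^2$;
\item if $z=0$ at $x^0$, then $\d_za(x^0)=0$ by parity, so $\n_ha(x^0)\neq0$, and we take $Z=(\n_ha,0)/|\n_ha|^2$.
\end{itemize}
Then $W_\sigma=b\,Z\cdot\n\ell_\sigma$, where $\ell_\sigma=\log(za-i\sigma)$ is defined with the principal branch. On $B$ we have
$$
|\ell_\sigma|\leq C+\big|\ln|z|\big|+\big|\ln|a|\big|,
$$
and the right-hand side is in $L^6(B)$ because $0$ is a regular value of $a$. An integration by parts gives
$$
\Big|\int\chi_0W_\sigma|\phi|^2dx\Big|=\Big|\int\ell_\sigma\,\div\big(\chi_0bZ|\phi|^2\big)dx\Big|\leq C\|\ell_\sigma\|_{L^6(B)}\|\phi\|_{L^3(B)}\|\phi\|_{H^1(B)},
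$$
which proves \eqref{core}.

Finally, the restriction map $E_o\to L^3(B)$ is compact, so its norm is as small as we like on a suitable closed subspace of finite codimension. We conclude with \eqref{farHardy} and \eqref{core}. $\blacksquare$

\begin{lem}
\sl{For every integer $k$ there is a subspace $Y\subset E_e$ of dimension $k$ such that $B_\sigma$ is negative definite on $Y\oplus E_o'$ for all small enough $\sigma>0$.}
\label{lemeven}
\end{lem}
\textbf{Proof:} For $g\in C_c^\infty(\R)$, the function $\phi=(x_1+ix_2)|x|^{-\frac32}g(\ln|x|)$ belongs to $E_e$. Its angular part has degree $1$, so
$$
\int\Big(|\n\phi|^2-\frac{5|\phi|^2}{|x|^2}\Big)dx=c\int_\R\Big(|g'|^2+\big(\tfrac94-5\big)|g|^2\Big)ds.
$$
Choose $g$ making this negative. Let $Y$ be spanned by $k$ dilates of $\phi$, with disjoint supports contained in a compact set $\cK\subset\{|x|>R\}$. By Proposition \ref{propprofile}, there is $c>0$ such that
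$$
\int\Big(|\n\phi_e|^2+\frac ba|\phi_e|^2\Big)dx\leq-c\|\n\phi_e\|_{L^2}^2\qquad\mbox{for all }\phi_e\in Y.
$$
On $\cK$ we have $|W_\sigma|\leq|b/a|\leq C$, and $W_\sigma$ tends to the real function $b/a$ outside $\{z=0\}$. So $\eta_\sigma=\|W_\sigma-b/a\|_{L^{3/2}(\cK)}$ tends to $0$ with $\sigma$. For $\phi_e\in Y$ and $\phi_o\in E_o'$, formula \eqref{split}, Lemma \ref{lemodd} and the Sobolev inequality give
$$
B_\sigma(\phi,\phi)\leq-(c-C\eta_\sigma)\|\n\phi_e\|_{L^2}^2-\tfrac1{250}\|\n\phi_o\|_{L^2}^2+C\eta_\sigma\|\n\phi_e\|_{L^2}\|\n\phi_o\|_{L^2}.
$$
This is negative definite for small $\sigma$. $\blacksquare$
\\

\textbf{Proof of Proposition \ref{propinv}:} Let $(O_n)$ be an increasing sequence of subspaces of $E_o$, with $\dim O_n=n$ and with dense union. Let $\Pi_n$ be the orthogonal projector on $E_n=E_e\oplus O_n$. On $E_n$, the form $B_\sigma$ is represented by $J+\Pi_nM_\sigma$, which is a compact perturbation of the identity. Denote by $m_n(\sigma)$ the number of its negative eigenvalues. This number is finite, and it is constant on any interval where the operator stays invertible.

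As $M_{\sigma_1}$ is compact, $B_{\sigma_1}$ is positive on a subspace of $E_e$ of finite codimension $n_1$. Therefore
$$
m_n(\sigma_1)\leq n+n_1\qquad\mbox{for all }n.
$$
Apply Lemma \ref{lemeven} with $k=n_0+n_1+1$. We obtain $\sigma_0\in]0,\sigma_1[$, independent of $n$, such that $B_{\sigma_0}$ is negative definite on $Y\oplus(O_n\cap E_o')$. Therefore
$$
m_n(\sigma_0)\geq k+n-n_0=n+n_1+1\qquad\mbox{for all }n.
$$
So for each $n$ there are $s_n\in[\sigma_0,\sigma_1]$ and a unit vector $\phi_n\in E_n$ such that $\phi_n=-J\Pi_nM_{s_n}\phi_n$.

Along a subsequence, $s_n\to\sigma$ and $\phi_n\rightharpoonup\phi$. Then $M_{s_n}\phi_n\to M_\sigma\phi$ strongly. Since $\Pi_n$ tends strongly to the identity, $\phi_n\to\phi$ strongly. Thus $\phi$ is a unit vector in the kernel of $J+M_\sigma$, and it solves \eqref{Rayleigh}. $\blacksquare$

\subsection{The viscous problem}
\label{secvisc}

In the similarity variables
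$$
\Om(t,x)=t^{-1}w(\tau,x/\sqrt t),\qquad\tau=\ln t,
$$
System \eqref{QG} becomes
\begin{equation}
\d_\tau w=\cL_0w-v[w]\cdot\n w,\qquad\cL_0=\G+\tfrac12x\cdot\n+1.
\label{simil}
\end{equation}
The function $A\bar w$ is a steady state, and the linearized operator is
$$
\cL_A=\cL_0+A(\cT+\cC).
$$
More precisely, $\cL_0$ denotes the generator on $L^2$ of the semigroup
$$
S_0(\tau)g=e^\tau\big(e^{(e^\tau-1)\G}g\big)(e^{\tau/2}\,\cdot).
$$
By Plancherel's theorem,
\begin{equation}
\|S_0(\tau)g\|_{L^2}\leq e^{\tau/4}\|g\|_{L^2},\qquad\|\n S_0(\tau)g\|_{L^2}\leq C(1+\tau^{-\frac12})e^{\tau/4}\|g\|_{L^2}.
\label{S0}
\end{equation}
Hence $\|\n(\lambda-\cL_0)^{-1}\|_{L^2\to L^2}\leq C\lambda^{-\frac12}$ for $\lambda\geq1$. It follows that $D(\cL_0)\subset H^1$ and that $\cT$ is $\cL_0$-bounded with relative bound zero. Moreover $\Re(\cT w|w)=0$. So $\cL_0+A\cT$, with domain $D(\cL_0)$, generates a semigroup of norm at most $e^{\tau/4}$ (\cite{EN}, Theorem III.2.7). As $\cC$ is bounded, $\cL_A$ generates a semigroup too, which we call $S(\tau)$.

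\begin{prop}
\sl{For every $d\geq1$ there is $A_d$ such that, for $A\geq A_d$, the operator $\cL_A$ has at least $d$ distinct eigenvalues with real part larger than $\frac12$.}
\label{propvisc}
\end{prop}
\textbf{Proof:} We work on $X_1$, which is invariant under all our operators. For $\Re\lambda>\frac1{4A}$, set
$$
R_A(\lambda)=(\lambda-A^{-1}\cL_0-\cT)^{-1},\qquad R_\infty(\lambda)=(\lambda-\cT)^{-1}.
$$
We have $\|R_A(\lambda)\|\leq(\Re\lambda-\frac1{4A})^{-1}$. For $g\in D(\cL_0)\cap X_1$ and $\Re\lambda>0$,
$$
R_A(\lambda)(\lambda-\cT)g=g+A^{-1}R_A(\lambda)\cL_0g\underset{A\to\infty}{\longrightarrow}g.
$$
The operator $\lambda-\cT$ is an isomorphism of $X_1$, so the functions $(\lambda-\cT)g$ are dense, and $R_A(\lambda)\to R_\infty(\lambda)$ strongly. Since $\cC$ is compact, $R_A(\lambda)\cC\to R_\infty(\lambda)\cC$ in norm. By equicontinuity, this convergence is locally uniform in $\{\Re\lambda>0\}$.

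Let $\sigma>0$ be an eigenvalue of $\cT+\cC$, with eigenvector $w$. The operator $I-R_\infty(\lambda)\cC$ is invertible for large $\lambda$. By the analytic Fredholm theorem, it is invertible on the boundary of every small enough closed disc centred at $\sigma$. Fix such a disc, with radius at most $\sigma/2$.

Suppose that $I-R_A(\lambda)\cC$ is invertible on the whole disc for a sequence $A\to\infty$. The inverses are holomorphic and uniformly bounded on the boundary. By the maximum principle they are uniformly bounded at $\sigma$. This contradicts the fact that $(I-R_A(\sigma)\cC)w\to0$.

So, for all large $A$, there is $\lambda$ in the disc for which $I-R_A(\lambda)\cC$ has a kernel. Then $A\lambda$ is an eigenvalue of $\cL_A$, and $\Re(A\lambda)\geq A\sigma/2$. We apply this to $d$ disjoint discs, centred at eigenvalues given by Proposition \ref{propinv}. $\blacksquare$
\\

We now fix $A\geq A_d$ and return to real valued functions.

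\begin{prop}
\sl{There exist $\beta>\frac14$ and $\mu>0$ with $\beta+\mu<\frac12$, and a bounded projector $P_u$ of $L^2$ which commutes with $S(\tau)$, with the following properties. Its range $X_u$ is contained in $H^1$, and $d\leq\dim X_u<\infty$. The semigroup extends to a group on $X_u$, and with $P_s=I-P_u$,
\begin{equation}
\begin{cases}
\|S(\tau)P_ug\|_{H^1}\leq Ce^{(\beta+\mu)\tau}\|g\|_{L^2}&\mbox{for }\tau\leq0,\\
\|S(\tau)P_sg\|_{H^1}\leq C(1+\tau^{-\frac12})e^{(\beta-\mu)\tau}\|g\|_{L^2}&\mbox{for }\tau>0,\\
\|S(\tau)P_sg\|_{H^1}\leq Ce^{(\beta-\mu)\tau}\|g\|_{H^1}&\mbox{for }\tau\geq0.
\end{cases}
\label{dicho}
\end{equation}}
\label{propdicho}
\end{prop}
\textbf{Proof:} For $g\in D(\cL_0)$ we have the Duhamel formula
$$
S(\tau)g=S_0(\tau)g+A\int_0^\tau S_0(\tau-s)(\cT+\cC)S(s)g\,ds,
$$
and $\cT+\cC$ is bounded from $H^1$ to $L^2$. Estimate \eqref{S0} and the singular Gronwall lemma give
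\begin{equation}
\|S(\tau)g\|_{H^1}\leq C\min\big(\tau^{-\frac12}\|g\|_{L^2},\|g\|_{H^1}\big)\qquad\mbox{for }0<\tau\leq1.
\label{smooth}
\end{equation}
By density this holds for all $g$, and $S$ is strongly continuous on $H^1$.

Since $\cC$ is compact, so is $S(1)-e^{\cL_0+A\cT}$ (\cite{EN}, Proposition IV.2.12 and its proof). Hence the spectrum of $S(1)$ in $\{|\lambda|>e^{1/4}\}$ consists of isolated eigenvalues of finite algebraic multiplicity. Choose $\beta\in]\frac14,\frac12[$ and $\mu\in]0,\frac12-\beta[$ such that the annulus $\{e^{\beta-2\mu}\leq|\lambda|\leq e^{\beta+2\mu}\}$ does not meet the spectrum. Let $P_u$ be the Riesz projector on the part of the spectrum which lies outside this annulus, towards infinity.

This projector has finite rank, and it commutes with $S(\tau)$ and with complex conjugation. Its range contains the $d$ independent eigenvectors given by Proposition \ref{propvisc}, and $X_u=S(1)X_u\subset H^1$. The spectral radius formula gives the exponential bounds in $L^2$, and \eqref{smooth} turns them into \eqref{dicho}. $\blacksquare$

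\section{Proof of Theorem \ref{th1}}

\subsection{Solutions with a prescribed unstable component}

We consider data $U_0\in L^2_{QG}$ whose potential vorticity has the form
\begin{equation}
\Om(U_0)=A\D\psi_0+\Om_0^r,\qquad\Om_0^r\in H^1.
\label{class}
\end{equation}
In similarity variables, the linear evolution of the regular part is
$$
w^r(\tau,x)=e^\tau\big(e^{e^\tau\G}\Om_0^r\big)(e^{\tau/2}x).
$$
Let $[g]=\|\n\D^{-1}g\|_{L^\infty}+\|\n g\|_{L^2}$. We have
$$
[g]\leq C\|g\|_{H^1},\qquad\|v[g]\cdot\n g'\|_{L^2}\leq[g]\,[g'].
$$
Under the above change of scale, the two terms of $[\,\cdot\,]$ are multiplied by $e^{\tau/2}$ and $e^{3\tau/4}$. Hence
\begin{equation}
[w^r(\tau)]\leq Ce^{\tau/2}\|\Om_0^r\|_{H^1}\qquad\mbox{for }\tau\leq0.
\label{wr}
\end{equation}
The function $w=A\bar w+w^r+f$ solves \eqref{simil} if and only if
\begin{equation}
\d_\tau f=\cL_Af+\cN(\tau,f),
\label{eqf}
\end{equation}
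where
$$
\cN(\tau,f)=-A\bar v\cdot\n w^r-Av[w^r]\cdot\n\bar w-v[w^r+f]\cdot\n(w^r+f).
$$
Therefore
\begin{equation}
\begin{cases}
\|\cN(\tau,f)\|_{L^2}\leq C[w^r]+C\big([w^r]+\|f\|_{H^1}\big)^2,\\
\|\cN(\tau,f)-\cN(\tau,f')\|_{L^2}\leq C\big([w^r]+\|f\|_{H^1}+\|f'\|_{H^1}\big)\|f-f'\|_{H^1}.
\end{cases}
\label{estN}
\end{equation}

For Theorem \ref{th2} we will also need solutions which start at a finite time from a convenient subspace. The functions whose Fourier transform lies in $C_c^\infty(\R^3\setminus\{0\})$ are dense in $L^2$. So we can fix a finite dimensional space $\cG$ of such functions for which $P_u:\cG\to X_u$ is an isomorphism. We call $\Theta$ its inverse.

\begin{prop}
\sl{There exist $c_0>0$ and $\tau_*\leq0$, independent of $U_0$, with the following property. Let $-\infty\leq\tau_-<\tau_+\leq\tau_*$ and $\zeta\in X_u$, and assume that
\begin{equation}
[w^r(\tau)]\leq c_0e^{\beta\tau}\ \mbox{ for }\tau\leq\tau_+,\qquad\|\zeta\|_{L^2}\leq c_0e^{\beta\tau_+}.
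\label{hyp}
\end{equation}
Then \eqref{eqf} has a mild solution on $[\tau_-,\tau_+]\cap\R$, continuous with values in $H^1$, such that
$$
\|f(\tau)\|_{H^1}\leq e^{\beta\tau},\qquad P_uf(\tau_+)=\zeta.
$$
If $\tau_-$ is finite, then $f(\tau_-)\in\cG$ and
\begin{equation}
\|f(\tau_-)\|_{L^2}\leq C'e^{(\beta+\mu)\tau_-},
\label{gain}
\end{equation}
where $C'$ depends on $\tau_+$ and $\|\Om_0^r\|_{H^1}$, but not on $\tau_-$.}
\label{propLP}
\end{prop}
\textbf{Proof:} We work in the unit ball for the norm $\|f\|_\beta=\sup e^{-\beta\tau}\|f(\tau)\|_{H^1}$. Define
$$
u_f(\tau)=S(\tau-\tau_+)\zeta-\int_\tau^{\tau_+}S(\tau-s)P_u\,\cN(s,f(s))\,ds
$$
and
$$
\cM f(\tau)=u_f(\tau)+S(\tau-\tau_-)P_s\Theta u_f(\tau_-)+\int_{\tau_-}^\tau S(\tau-s)P_s\,\cN(s,f(s))\,ds.
$$
The middle term is omitted when $\tau_-=-\infty$. We may assume that $c_0\leq1$. By \eqref{dicho}, \eqref{estN} and \eqref{hyp},
$$
\|\cM f\|_\beta\leq C(c_0+e^{\beta\tau_+}),\qquad\|\cM f-\cM f'\|_\beta\leq Ce^{\beta\tau_+}\|f-f'\|_\beta,
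$$
with $C$ independent of $\tau_\pm$. So $\cM$ is a contraction of the unit ball if $c_0$ and $e^{\tau_*}$ are small. Its fixed point is a mild solution of \eqref{eqf}, and $P_uf(\tau_+)=\zeta$.

If $\tau_-$ is finite, then
$$
f(\tau_-)=u_f(\tau_-)+P_s\Theta u_f(\tau_-)=\Theta u_f(\tau_-)\in\cG.
$$
Since $2\beta>\frac12$, estimates \eqref{wr} and \eqref{estN} give $\|\cN(s,f(s))\|_{L^2}\leq C'e^{s/2}$. We insert this in the definition of $u_f(\tau_-)$ and use $\beta+\mu<\frac12$ to obtain \eqref{gain}. $\blacksquare$

\subsection{Return to the physical variables}

\begin{lem}
\sl{In the setting of Proposition \ref{propLP}, let $t_-=e^{\tau_-}\geq0$, $T=e^{\tau_+}$, and
$$
\Om^f(t,x)=t^{-1}f(\ln t,x/\sqrt t),\qquad U^f=\cU\D^{-1}\Om^f.
$$
Then $U^f\in C([t_-,T],H^1)$, with $U^f(0)=0$ if $t_-=0$. The field $U=e^{t\G}U_0+U^f$ belongs to $C(]t_-,T],H^2)$, solves \eqref{QG} on $]t_-,T]$, and satisfies $\|U(t)\|_{L^\infty}\leq Ct^{-\frac12}$.}
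\label{lemphys}
\end{lem}
\textbf{Proof:} Let $\Om=e^{t\G}\Om(U_0)+\Om^f$ and $v=v[\Om]$. In similarity variables, $\Om$ is $w=A\bar w+w^r+f$. Write the mild form of \eqref{eqf} with $S_0$ instead of $S$, and note that $A(\cT+\cC)f+\cN=-v[w]\cdot\n w$. In the original variables this gives, for $t_-<s<t\leq T$,
\begin{equation}
\Om^f(t)=e^{(t-s)\G}\Om^f(s)-\int_s^te^{(t-t')\G}\div(v\Om)(t')\,dt'.
\label{Duh}
\end{equation}
The bounds on $\bar w$, $w^r$ and $f$ give
$$
\|\n\D^{-1}\Om(t)\|_{L^\infty}\leq Ct^{-\frac12},\qquad\|\Om(t)\|_{L^2}\leq Ct^{-\frac14}+\|\Om_0^r\|_{L^2},\qquad\|\Om^f(t)\|_{L^2}\leq t^{\beta-\frac14}.
$$
So $\|v\Om\|_{L^2}=O(t^{-\frac34})$ is integrable in time, and we can let $s\to t_-$ in \eqref{Duh}. If $t_-=0$, the first term tends to $0$ in $L^2$ because $\beta>\frac14$. If $t_->0$, then $\Om^f(t_-)\in\dot H^{-1}$ because $f(\tau_-)\in\cG$. In both cases $\Om^f\in C([t_-,T],\dot H^{-1}\cap L^2)$, which means that $U^f\in C([t_-,T],H^1)$. The remaining assertions follow from \eqref{Duh} and from the continuity of $f$ in $H^1$. $\blacksquare$
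\\

\textbf{End of the proof of Theorem \ref{th1}:} The datum \eqref{datum} is compactly supported and is $O(|x|^{-1})$, so it lies in $L^2_{QG}$. It has the form \eqref{class} with
$$
\Om_0^r=\D\big(\phi-A(1-\chi)\psi_0\big),
$$
which is smooth and belongs to $H^1$. Since $\beta<\frac12$, estimate \eqref{wr} shows that the first condition in \eqref{hyp} holds if $\tau_+$ is negative enough. Fix such a $\tau_+$ and take $\tau_-=-\infty$.

For each $\zeta$ in a ball of $X_u$, Proposition \ref{propLP} and Lemma \ref{lemphys} provide a solution $U^\zeta\in C([0,T],L^2)$ with $U^\zeta(0)=U_0$. It is $H^2$ for $t>0$. By Proposition \ref{propQG} of the appendix, it extends to a global solution, which is smooth for $t>0$ and satisfies the energy equality between any two positive times. Letting the smaller time go to $0$, we obtain \eqref{energy} with equality. So $U^\zeta$ is a Leray solution, and \eqref{bounds} follows from Lemma \ref{lemphys}.

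The parameter is recovered from $U^\zeta(T)$ by $\zeta=P_uf(\tau_+)$. If two of our solutions agree at some time in $]0,T]$, they agree at time $T$ by uniqueness in $H^1$, and so they have the same parameter. Since $\dim X_u\geq d$, the theorem is proved. The explicit choice of $\psi_0$ is, up to the factor $F$, the one in Proposition \ref{propprofile}. $\blacksquare$

\section{Proof of Theorem \ref{th2}}

For $U_0\in L^2_{QG}$ and $t>0$, let $V^t$ be the global solution of \eqref{QG} with datum $e^{t\G}U_0$. We first choose $U_0$ so that $V^t$ oscillates as $t\to0$. To this end we add to $U_0^0$ a sequence of small perturbations at widely separated scales, which push the solution alternately in two opposite unstable directions.

\subsection{Construction of the datum}

Let $w_0^r$ be associated with $U_0^0$. By \eqref{wr}, we can fix $\tau_+\leq\tau_*$ such that $[w_0^r(\tau)]\leq\frac{c_0}2e^{\beta\tau}$ for $\tau\leq\tau_+$. Set $T=t_0=e^{\tau_+}$ and $\delta_0=\delta$. Fix $\zeta\in X_u$ with $\|\zeta\|_{L^2}=c_0e^{\beta\tau_+}$.

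We construct by induction times $t_k=e^{\tau_k}\leq t_{k-1}/2$, numbers $\delta_k>0$, and data $U_0^k$ of the form \eqref{class}, such that
\begin{equation}
\begin{cases}
[w_k^r(\tau)-w_{k-1}^r(\tau)]\leq2^{-k-1}c_0e^{\beta\tau}\quad\mbox{for }\tau\leq\tau_+,\\
\|U_0^k-U_0^{k-1}\|_{H^1}\leq2^{-k}\min_{j<k}\delta_j.
\end{cases}
\label{induc}
\end{equation}

Assume that the first $k-1$ steps are done. Then $w_{k-1}^r$ satisfies \eqref{hyp}. For a time $t_k$ to be chosen, apply Proposition \ref{propLP} to $U_0^{k-1}$, with $\tau_-=\tau_k$ and with the unstable component $(-1)^k\zeta$. Call $f_k$ the solution, and let $g_k=f_k(\tau_k)\in\cG$. By \eqref{gain},
$$
\|g_k\|_{L^2}\leq C_k\,t_k^{\beta+\mu},
$$
where $C_k$ does not depend on $t_k$. Define
$$
p_k(x)=t_k^{-1}\big(e^{-\G}g_k\big)(x/\sqrt{t_k}),\qquad U_0^k=U_0^{k-1}+\cU\D^{-1}p_k.
$$
The space $e^{-\G}\cG$ is finite dimensional, and its elements have their spectrum in a fixed annulus. So $p_k$ is a Schwartz function, and scaling gives
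$$
\|U_0^k-U_0^{k-1}\|_{H^1}\leq Ct_k^{-\frac14}\|g_k\|_{L^2}\leq CC_k\,t_k^{\beta+\mu-\frac14}
$$
and
$$
[w_k^r(\tau)-w_{k-1}^r(\tau)]\leq C\|g_k\|_{L^2}\min\big(1,e^{(\tau-\tau_k)/2}\big)\leq CC_k\,t_k^\mu\,e^{\beta\tau}.
$$
Thus \eqref{induc} holds if $t_k$ is small enough, and we fix such a $t_k$.

Let $\widetilde V_k$ be the solution of \eqref{QG} on $[t_k,T]$ which Lemma \ref{lemphys} associates with $U_0^{k-1}$ and $f_k$. Since $e^{t_k\G}p_k=t_k^{-1}g_k(\cdot/\sqrt{t_k})$, we have
\begin{equation}
\begin{cases}
\widetilde V_k(t_k)=e^{t_k\G}U_0^k,\\
\Om(\widetilde V_k(T))=e^{T\G}\Om(U_0^{k-1})+T^{-1}f_k(\tau_+,\cdot/\sqrt T).
\end{cases}
\label{Vk}
\end{equation}
By the stability estimate \eqref{stab}, we can choose $\delta_k>0$ such that, for every $U_0\in L^2_{QG}$,
\begin{equation}
\|U_0-U_0^k\|_{L^2}\leq\delta_k\quad\Longrightarrow\quad\|V^{t_k}(T-t_k)-\widetilde V_k(T)\|_{L^2}\leq\frac1k.
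\label{deltak}
\end{equation}
This completes the induction.

By \eqref{induc}, $U_0^k-U_0^0$ converges in $H^1$. We define $U_0=\lim U_0^k$. Then $\|U_0-U_0^k\|_{H^1}\leq\delta_k$ for all $k\geq0$, so that \eqref{deltak} applies for every $k\geq1$.

\subsection{End of the proof}

We have $(f_k(\tau_+)|P_u^*\zeta)=(-1)^k\|\zeta\|_{L^2}^2$ and $\|f_k(\tau_+)\|_{L^2}\leq1$. If $\varphi\in C_c^\infty(\R^3)$ is close enough to $P_u^*\zeta$ in $L^2$, it follows that
$$
(-1)^k(f_k(\tau_+)|\varphi)\geq\tfrac12\|\zeta\|_{L^2}^2\qquad\mbox{for all }k.
$$
Let $H\in C_c^\infty(\R^3,\R^4)$ be the field such that $(U|H)=(\Om(U)|\varphi(\cdot/\sqrt T))$ for all $U$. In the second line of \eqref{Vk}, the first term converges in $L^2$. Hence the bounded sequence $(\widetilde V_k(T)|H)$ does not converge.

By \eqref{QGvel} and the energy bound, the functions $h_k(s)=(V^{t_k}(s)|H)$ are uniformly Lipschitz on $\R_+$:
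$$
|h_k'(s)|\leq\|U_0\|_{L^2}\|\G H\|_{L^2}+\|U_0\|_{L^2}^2\|\n\cQ H\|_{L^\infty}.
$$
Together with \eqref{deltak}, this shows that $h_k(T)$ does not converge. By Ascoli's theorem, $h_k$ does not converge in the sense of distributions on $]0,\infty[$ either.

It remains to compare \eqref{PE} with \eqref{QG}. Let $t=1/|\ln\ee|$. The datum $V_0=e^{t\G}U_0$ satisfies
$$
\|V_0\|_{L^2}\|\n V_0\|_{L^2}\leq C|\ln\ee|^{\frac12}\|U_0\|_{L^2}^2,\qquad\|V_0\|_{H^6}\leq C|\ln\ee|^3\|U_0\|_{L^2}.
$$
So Proposition \ref{propPE} applies for all small $\ee$. The solution $U_\ee$ is global and smooth, and
\begin{equation}
\big\|U_\ee-V^{1/|\ln\ee|}\big\|_{L^\infty(\R_+,H^1)}\leq\ee^{\frac12}.
\label{compare}
\end{equation}
Taking $\ee=e^{-1/t_k}$ gives both assertions of the second point. $\blacksquare$

\subsection{Proof of Corollary \ref{cor1}}

The Fourier transform of $\n(\chi\psi_0)$ is $O(\langle\xi\rangle^{-2})$, so this function belongs to $H^s$ for $s<\frac12$. Since $\psi_0$ is homogeneous of degree $0$,
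$$
\|\cU(\chi(\cdot/\ell)\psi_0)\|_{H^s}\leq C\ell^{\frac12-s}\underset{\ell\to0}{\longrightarrow}0.
$$
The fields $\cU\phi$ with $\phi\in C_c^\infty$ are dense in $H^s_{QG}$. So the data \eqref{datum} are dense, even with $A$ fixed. Since $\delta$ is arbitrary, so are the data of Theorem \ref{th2}.

Now let $U_0\in H^{\frac12}_{QG}$. The Fujita-Kato and weak-strong uniqueness theorems hold for \eqref{QGvel} with their Navier-Stokes proofs (see \cite{FC,FC2} and \cite{BCD}, Chapter 5). The local solution $V$ is in $H^1$ at positive times. By Proposition \ref{propQG} it is therefore global, with $\n V\in L^2(\R_+,L^3)$, and it is the only Leray solution. The first inequality in \eqref{stab} shows that $V^t\to V$ in $L^\infty(\R_+,L^2)$ as $t\to0$. Estimate \eqref{compare} holds for any $U_0\in L^2_{QG}$, and the conclusion follows. $\blacksquare$

\section{Appendix}

We return to the original coordinates. The first part recalls the theory of strong solutions of \eqref{QG}. The second one proves the quasi-geostrophic approximation for smooth well-prepared data, with the dependence on the datum that was needed above. The method is the classical one of a first order corrector, and it applies to all $F$.

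\subsection{Strong solutions of the limit system}

\begin{prop}
\sl{Let $V_0\in H^1_{QG}$ and $\kappa=\|V_0\|_{L^2}\|\n V_0\|_{L^2}$. System \eqref{QG} has a unique solution $V\in C(\R_+,H^1)$ with $\n V\in L^2(\R_+,H^1)$. It is smooth for $t>0$, it satisfies the energy equality, and for every integer $k\geq1$,
\begin{equation}
\begin{cases}
\displaystyle\int_0^\infty\big(\|V\|_{L^\infty}^2+\|\n V\|_{L^3}^2\big)dt\leq C\kappa,\\[2mm]
\|V\|_{L^\infty H^k}+\|\n V\|_{L^2H^k}\leq C_ke^{C_k\kappa}\|V_0\|_{H^k}.
\end{cases}
\label{estV}
\end{equation}
If $V'$ is another such solution, then
\begin{equation}
\|V-V'\|_{L^\infty L^2}\leq e^{C\|\n V\|_{L^2L^3}^2}\|V_0-V_0'\|_{L^2}\leq e^{C\kappa}\|V_0-V_0'\|_{L^2}.
\label{stab}
\end{equation}}
\label{propQG}
\end{prop}
\textbf{Proof:} Global well-posedness is Theorem 2 of \cite{FC2}. It comes from the $L^2$ estimates for $V$ and for $\Om(V)$, which hold for all $F>0$ and give
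$$
\|V\|_{L^\infty\dot H^j}+\|\n V\|_{L^2\dot H^j}\leq C\|V_0\|_{\dot H^j},\qquad j=0,1.
$$
The first line of \eqref{estV} follows, because
$$
\|V\|_{L^\infty}^2+\|\n V\|_{L^3}^2\leq C\|\n V\|_{L^2}\|\n^2V\|_{L^2}.
$$
For the second line we perform an $H^k$ estimate on \eqref{QGvel}, using $\|V\otimes V\|_{H^k}\leq C_k\|V\|_{L^\infty}\|V\|_{H^k}$ and Gronwall's lemma. Iterating this estimate from suitable positive times gives smoothness. Finally, \eqref{stab} follows from the $L^2$ estimate for $V-V'$, in which the nonlinear term is at most $C\|\n V\|_{L^3}\|V-V'\|_{L^2}\|\n(V-V')\|_{L^2}$. $\blacksquare$

\subsection{Approximation of the Primitive Equations}

\begin{prop}
\sl{There is a constant $C_1$, depending only on $F,\nu,\nu'$, with the following property. Let $V_0\in H^k_{QG}$ for all $k$, let $V$ and $\kappa$ be as above, and set
$$
K=(1+\|V_0\|_{H^6})^3e^{C_1(1+\kappa)}.
$$
If $\ee K^2\leq1$, then \eqref{PE} with datum $V_0$ has a unique global smooth solution in $C(\R_+,H^1)$, and
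$$
\|U_\ee-V\|_{L^\infty(\R_+,H^1)}\leq\ee K\leq\ee^{\frac12}.
$$}
\label{propPE}
\end{prop}
\textbf{Proof:} Let $\mathbb P$ be the Leray projector, acting on the first three components, and let $\cB=\mathbb P\cA$. On divergence-free fields, $\cB$ is a skew-adjoint Fourier multiplier. Its symbol has the eigenvalues
$$
0\qquad\mbox{and}\qquad\pm i\,\frac{(\xi_3^2+F^{-2}|\xi_h|^2)^{\frac12}}{|\xi|},
$$
and its kernel is the range of $\cQ$. So $\cB$ has an inverse on the divergence-free fields annihilated by $\cQ$, and this inverse is a bounded Fourier multiplier.

Write $V=(v,\theta)$. By \eqref{QGvel},
$$
\d_tV+\mathbb P\,\div(v\otimes V)-LV=G,\qquad G=(I-\cQ)\big(\mathbb P\,\div(v\otimes V)-LV\big).
$$
Let $V_1=(v_1,\theta_1)=-\cB^{-1}G$ and $V_a=(v_a,\theta_a)=V+\ee V_1$. Then
$$
\d_tV_a+\mathbb P\,\div(v_a\otimes V_a)-LV_a+\ee^{-1}\cB V_a=\ee G_1,
$$
where
$$
G_1=\d_tV_1-LV_1+\mathbb P\,\div(v\otimes V_1+v_1\otimes V+\ee v_1\otimes V_1).
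$$

By \eqref{estV}, the norms $\|V\|_{L^\infty H^6}$, $\|\n V\|_{L^2H^6}$ and $\|V\|_{L^2L^\infty}$ are at most
$$
M=(1+\|V_0\|_{H^6})e^{C(1+\kappa)}.
$$
We take $C_1$ so large that $\ee M^2\leq1$. The product laws give
$$
\|V_1\|_{L^\infty H^4}+\|V_1\|_{L^2H^4}+\|\d_tV\|_{L^2H^3}\leq CM^2.
$$
Up to bounded multipliers, $\d_tV_1$ is the divergence of $\d_t(v\otimes V)$ plus the divergence of $\n\d_tV$. The other terms of $G_1$ are also in divergence form. Hence
$$
\big\||D|^{-1}G_1\big\|_{L^2H^1}\leq CM^3,\qquad\int_0^\infty\big(\|V_a\|_{L^\infty}^2+\|\n V_a\|_{L^3}^2\big)dt\leq C(1+\kappa).
$$

As for the Navier-Stokes system, \eqref{PE} has a unique local smooth solution, which persists as long as its $H^1$ norm stays bounded. Let $\cR_\ee=U_\ee-V_a$, so that $\|\cR_\ee(0)\|_{H^1}\leq C\ee M^2$. The penalized term does not contribute to the $H^1$ estimate. We use the inequalities
$$
\|f\otimes g\|_{H^1}\leq C\big(\|f\|_{L^\infty}+\|\n f\|_{L^3}\big)\|g\|_{H^1},\qquad\|f\|_{L^\infty}+\|\n f\|_{L^3}\leq C\|\n f\|_{H^1}.
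$$
With $\nu_0=\min(\nu,\nu')$, they give
\begin{multline*}
\frac d{dt}\|\cR_\ee\|_{H^1}^2+\nu_0\|\n\cR_\ee\|_{H^1}^2\leq C\|\cR_\ee\|_{H^1}\|\n\cR_\ee\|_{H^1}^2\\
+C\big(\|V_a\|_{L^\infty}^2+\|\n V_a\|_{L^3}^2\big)\|\cR_\ee\|_{H^1}^2+C\ee^2\big\||D|^{-1}G_1\big\|_{H^1}^2.
\end{multline*}
As long as $C\|\cR_\ee\|_{H^1}\leq\nu_0$, Gronwall's lemma yields
$$
\|\cR_\ee\|_{H^1}\leq C\ee M^3e^{C(1+\kappa)}.
$$
If $C_1$ is large enough, the right-hand side is at most $\frac12\ee K\leq\frac1{2K}<\nu_0/C$. By continuity the bound then holds for all times, and the solution is global. Adding $\|\ee V_1\|_{L^\infty H^1}\leq\frac12\ee K$ ends the proof. $\blacksquare$

\end{document}
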